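\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title{Posterior Sampling in Polylogarithmically Many Passes over the Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Stochastic gradient samplers were introduced in the hope that a posterior draw could be made as cheap as a point estimate. We prove that for tall data it can, up to logarithmic factors. Suppose that the negative log posterior on $\R^d$ is a strongly convex sum of $N$ smooth convex terms, with condition number $\kappa$. We construct a sampler which, from an arbitrary starting point, reaches total variation error $\varepsilon$ after $\widetilde O(N+\kappa+d^2)$ evaluations of single terms, with polylogarithmic dependence on $1/\varepsilon$. The best earlier bound was $\widetilde O(N+\kappa\sqrt{Nd})$. When $N\gtrsim\kappa+d^2$, polylogarithmically many passes over the data therefore suffice, and this is optimal up to the logarithms. The posterior need not be close to a Gaussian, and no warm start or higher derivatives are required. The proof rests on a concentration inequality for the vector of likelihood terms and on a nonlinear correction for the noise caused by subsampling.

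\section{Introduction}

Much of Bayesian computation comes down to drawing from a density
\begin{equation}\label{eq:post}
\pi(x)\propto e^{-f(x)},\qquad f=\sum_{i=1}^N f_i,\qquad x\in\R^d,
\end{equation}
where each $f_i$ comes from one observation or from the prior. We measure cost in \emph{queries}. A query returns $f_i(x)$ and $\nabla f_i(x)$ for one index $i$ and one point $x$, so a pass over the data costs $N$ queries. We work under the usual conditions of finite-sum optimisation.

\begin{assumption}\label{ass}
Each $f_i$ is convex with $\ell_i$-Lipschitz gradient, and $f$ is $\alpha$-strongly convex. These constants are known, and $\kappa=\alpha^{-1}\sum_i\ell_i$.
\end{assumption}

With a fixed Gaussian prior and likelihood terms of bounded curvature, $\kappa$ is of order $N$. This is the main case to keep in mind.

Stochastic gradient Langevin dynamics (SGLD) \cite{WT} avoids a pass per step by subsampling the gradient. Vollmer, Zygalakis and Teh \cite{VZT} quantified the resulting bias and proposed a modified scheme which removes the subsampling bias to first order. They also asked how much is saved as $N$ grows. In their Gaussian example the saving disappears once the error is measured relative to the posterior variance, and further negative results followed \cite{Nag,BDM,JPS}. Control variates built at the mode give large savings when the posterior is close to a Gaussian or well conditioned \cite{BFFN,BFR}.

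For the whole class in Assumption~\ref{ass}, a gap between optimisation and sampling has remained. The mode can be found with $\widetilde O(N+\kappa)$ queries \cite{XZ}. Variance-reduced Langevin schemes pay polynomial factors in $d$ and $1/\varepsilon$ \cite{Cha}. The first bound with polylogarithmic dependence on $1/\varepsilon$ was $\widetilde O(N+\kappa\sqrt{Nd}+\kappa d)$, due to Lee, Shen and Tian \cite{LST}. Chen, Chewi, Daskalakis and Rakhlin \cite{CCDR} improved it to $\widetilde O(N+\kappa\sqrt{Nd})$. For $\kappa\asymp N$ this amounts to about $\sqrt{Nd}$ passes. We show that
\begin{equation}\label{eq:main}
\widetilde O(N+\kappa+d^2)
\end{equation}
queries suffice. For $N\ge d^2$ this is the cost of finding the mode by the method of \cite{XZ}. No sampler can use $o(N)$ queries, so \eqref{eq:main} determines the complexity up to logarithms when $N\gtrsim\kappa+d^2$.

The proof has two parts. The first reduces the problem to targets in which every term has some curvature along its own gradient. To create that curvature we observe each term with Gaussian noise and redraw $x$ given the observations. This combines the Gibbs structure of the proximal sampler \cite{LST} with one auxiliary variable per datum, as in \cite{MA}. Although there are at least $N$ observations, the chain converges in logarithmically many steps. The reason is that a vector of convex likelihood terms, each of which is small with high probability, has Gaussian concentration on a polylogarithmic scale. We prove this by running stochastic localisation \cite{Eld} in the space of likelihood values, with a bootstrap in the spirit of \cite{Eld,Chen}.

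The second part samples the curved targets with a kinetic process which looks at one term at a time. Its velocity updates are corrected so that the subsampling error is superpolynomially small. The correction is related to the modified SGLD of \cite{VZT} and to the velocity jump processes of \cite{MRZ}. It creates friction, and the added curvature is what controls that friction. Convergence from a cold start uses the Wasserstein method of Lu \cite{Lu}, which was applied to piecewise deterministic samplers in \cite{MW,LL}.

Section~\ref{sec:toy} uses a Gaussian model to give the lower bound and to motivate the correction. Section~\ref{sec:review} fixes notation and recalls known inequalities. Sections~\ref{sec:outer} and \ref{sec:inner} contain the two parts of the argument, and Section~\ref{sec:main} combines them into the main result, Theorem~\ref{thm:main}. Section~\ref{sec:logit} treats logistic regression and Section~\ref{sec:concl} lists what remains open. Two calculus lemmas are proved in the appendix.

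\section{A Gaussian Toy Model}\label{sec:toy}

Let $d=1$ and $f_i(x)=(x-z_i)^2/2$ for data $z_1,\dots,z_N$. The posterior is $\mathcal N(\bar z,1/N)$ and $\kappa=1$.

\subsection{The Cost of Reading the Data}

The following argument is standard.

\begin{proposition}\label{prop:lower}
A sampler which makes at most $q$ queries and has total variation error at most $1/5$ for all data satisfies $q\ge N/2$.
\end{proposition}

\begin{proof}
Compare the data $z=0$ with the data in which one uniformly chosen entry is changed to $10\sqrt N$. The posteriors are more than $0.99$ apart. With the same random seed, the outputs agree unless the changed entry is queried, which has probability at most $q/N$. Hence $0.99\le 2/5+q/N$.
\end{proof}

\subsection{The Bias of Plain Subsampling}

Move the mode to the origin and subtract from each term its tangent there, so that every term has gradient $x$. Let $\dot x=v$, and redraw $v$ from the standard normal law $\gamma$ at rate one. Let each term, at rate $\lambda>1$, apply the kick $v\mapsto v-x/\lambda$. This costs $\lambda$ passes per unit time. The stationary moment equations are $\E xv=0$, $\E v^2=N\E x^2$ and $\E v^2=1+N\E x^2/\lambda$, whence
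\[
N\,\E x^2=(1-1/\lambda)^{-1}.
\]
Even with control variates, the relative error in the variance is inversely proportional to the number of passes.

There is a way to remove this error. Free flight changes the equilibrium density at the relative rate $Nxv$. The kicks would cancel this exactly if, with $\delta=x/\lambda$, each of them turned $\gamma$ into $(1-\delta v)\gamma$. A shift by $-\delta$ does so only to first order. The time-one flow of
\[
\frac{dv}{ds}=-\frac{\delta}{1-s\delta v}
\]
does so exactly, away from the far tails. Its displacement is $-\delta-\delta^2v/2+\cdots$, so the correction acts as a friction along the gradient of the term. For a general posterior there are $N$ such friction forces, and the main task is to show that they do not slow the sampler down.

\section{Notation and Review of Known Inequalities}\label{sec:review}

\subsection{Centring and Splitting}

Rescale so that $\alpha=1$. The letters $c,C$ denote positive absolute constants. Given a starting point $x_{\rm in}$ and $\varepsilon\in(0,1)$, put
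\[
L=\big\lceil C\log\big(2+N+\kappa+d+\varepsilon^{-1}+|\nabla f(x_{\rm in})|\big)\big\rceil .
\]
Here $C$ is so large that $L$ exceeds every absolute constant needed below and $(N+\kappa+d^2)L^{100}\le\varepsilon e^L$. We write $\negl$ for any quantity bounded by $e^{-cL^3}$, and call it negligible. Such a bound survives taking a square root and multiplying by $e^{CL^2}$. Set
\[
A=L^4,\qquad D=dL^4,\qquad p=L^{-5},\qquad S=L^9,\qquad \sigma=L^{13},\qquad\beta=\sigma^{-2}.
\]

Under Assumption~\ref{ass}, the method of \cite{XZ} halves the expected optimality gap with $C(N+\kappa)$ queries. So $C(N+\kappa)L$ queries give, with probability at least $1-e^{-L}$, a point where $|\nabla f|\le e^{-L}$. Take this point as the origin and put
\[
\psi_i(x)=f_i(x)-f_i(0)-\ip{\nabla f_i(0)}{x},\qquad U=\sum_i\psi_i .
\]
By the log-Sobolev and Pinsker inequalities, the measure proportional to $e^{-U}$ is within $e^{-L}$ of \eqref{eq:post} in total variation. From now on $\pi$ denotes this measure. Note that $U(x)\ge|x|^2/2$.

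A \emph{splitting} is a list $g=(g_1,\dots,g_n)$ obtained by replacing each $\psi_i$ with $n_i\ge\max(1,\ell_i)$ copies of $\psi_i/n_i$. We always require $n\le e^L$. The pieces are convex, nonnegative and $1$-smooth, they vanish at $0$, and they sum to $U$. With the Bregman divergence $B_h(y,x)=h(y)-h(x)-\ip{\nabla h(x)}{y-x}$, smoothness gives
\begin{equation}\label{eq:smooth}
|\nabla g_j|^2\le2g_j,\qquad|\nabla g_j(x)-\nabla g_j(y)|^2\le2B_{g_j}(x,y).
\end{equation}

\subsection{Tails and Transport}

We call a probability measure $\mu\propto e^{-G}$ on $\R^d$ \emph{admissible} if $G-U/2$ is convex and minimised at $0$.

\begin{lemma}\label{lem:tails}
Let $\mu$ be admissible and let $M_j$ be a median of $g_j$ under $\mu$.
\begin{enumerate}
\item[(a)] $\mu(U)\le2d$, $\mu(e^{U/4})\le2^d$ and $\mu(U>D)=\negl$.
\item[(b)] $\mu(g_j)\le C(1+M_j)$, and $\mu(g_j\mathbf 1_{g_j>w})=\negl$ whenever $w\ge\max(A/2,2M_j)$.
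\end{enumerate}
\end{lemma}

\begin{proof}
Normalise $G(0)=0$, so that $U\le 2G$. Convexity gives $\mu(G)\le\mu(\ip{\nabla G}{x})=d$. It also gives $G(x/2)\le G(x)/2$, and hence $\int e^{-G/2}\le2^d\int e^{-G}$. This proves (a). By \eqref{eq:smooth}, $\sqrt{g_j}$ is $1$-Lipschitz. Since $G$ is $\frac12$-strongly convex, $\mu(\sqrt{g_j}>\sqrt{M_j}+t)\le Ce^{-ct^2}$ \cite{Led}, which proves (b).
\end{proof}

The first statement below is the transport inequality of \cite{BL,CE}. The second is displacement convexity \cite{McC}.

\begin{lemma}\label{lem:transport}
Let $\mu\propto e^{-G}$ on a convex subset of $\R^d$ with nonempty interior, where $G$ is convex. Let $\KL(\nu|\mu)<\infty$, let $x\sim\mu$, and let $y\sim\nu$ be the image of $x$ under the Brenier map. Then $\E B_G(y,x)\le\KL(\nu|\mu)$. For $t\in[0,1]$, the law $\nu_t$ of $x+t(y-x)$ satisfies $\KL(\nu_t|\mu)\le t\,\KL(\nu|\mu)$.
\end{lemma}

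\section{Reduction to Curved Targets}\label{sec:outer}

Given a splitting, we call a measure \emph{curved} if it is proportional to $\exp(-\sum_jF_j(g_j))$, where the $F_j$ are known convex functions on $[0,\infty)$ with
\begin{equation}\label{eq:curved}
\tfrac12\le F_j'\le2,\qquad F_j''(u)\ge\frac{\beta}{1+u}\quad\text{for }0\le u\le e^L .
\end{equation}
The second inequality is meant in the sense of distributions. Curved measures are admissible. In this section we sample $\pi$ using polylogarithmically many draws from curved measures.

\subsection{Concentration of the Likelihood Terms}

We say that a splitting \emph{resolves} $\mu$ if $\mu(g_j>1/D)\le p$ for every $j$. For $J\subset\{1,\dots,n\}$ write $g_J=(g_j)_{j\in J}$, and define the compact convex set
\[
\cC_J=\{U\le D,\ g_j\le A\text{ for all }j\in J\}.
\]
If $\mu$ is admissible and resolved, then $\mu(\cC_J^c)=\negl$ by Lemma~\ref{lem:tails}.

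\begin{theorem}\label{thm:conc}
Let $\mu$ be admissible and resolved, and let $\bar\mu=\mu(\cdot\,|\,\cC_J)$. For every $1$-Lipschitz $h:\R^J\to\R$ and every $t\in\R$,
\[
\log\bar\mu\big(e^{th(g_J)}\big)\le t\,\bar\mu(h(g_J))+St^2/4 .
\]
\end{theorem}

\begin{proof}
Write $\cC=\cC_J$, $g=g_J$ and $E_j=\{g_j>1/D\}$. For $0\le l\le3L$, let $\mathcal M_l$ consist of the probability measures $\nu\propto e^{-G}\mathbf 1_{\cC}$ such that
\[
G-\Big(\frac12-\frac{l}{12L}\Big)U\ \text{ is convex},\qquad\nu(E_j)\le2p\Big(1+\frac{l}{3L}\Big)\quad(j\in J).
\]
Then $\bar\mu\in\mathcal M_0$. Let $\Sigma_l\ge A$ be the least number for which
\begin{equation}\label{eq:Sigma}
|\nu(g\,|\,\Gamma)-\nu(g)|^2\le\Sigma_l\log\frac{e}{\nu(\Gamma)}
\end{equation}
for all $\nu\in\mathcal M_l$ and all sets $\Gamma$ of positive measure. Trivially $\Sigma_l\le nA^2\le2^{3L}$. We shall show that $\Sigma_l\le CA+\Sigma_{l+1}/2$. Fix $l<3L$, $\nu\in\mathcal M_l$ and $\Gamma$, and put
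\[
r=\log\frac{e}{\nu(\Gamma)},\qquad\tau=\frac1{L^4\Sigma_{l+1}}.
\]

\emph{Step 1: localisation.} Let $X\sim\nu$ and $\omega_t=tg(X)+W_t$, where $W$ is an independent Brownian motion in $\R^J$. The law of $X$ given the observations up to time $t$ is
\[
\nu_t\propto\exp\big(\ip{\omega_t}{g}-t|g|^2/2\big)\,\nu .
\]
By the filtering equation \cite{LS}, $\nu_t(E)$ is a continuous martingale for each set $E$. Its quadratic variation grows at the rate $\nu_t(E)^2|\nu_t(g|E)-\nu_t(g)|^2$.

Stop at time $\tau$, or earlier if some coordinate of $\omega_t$ reaches $1/(12L)$ or some $\nu_t(E_j)$ reaches $\nu(E_j)+2p/(3L)$. Call this time $\zeta$. Up to $\zeta$ we have $\nu_t\in\mathcal M_{l+1}$. By \eqref{eq:Sigma}, the quadratic variation of $\nu_t(E_j)$ up to $\zeta$ is at most $Cp^2L^{-4}\log L$. Also $\tau g_j\le L^{-4}$ on $\cC$. The exponential martingale inequality and a union bound give
\[
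\PP(\zeta<\tau)\le Cn\exp(-cL^2/\log L)\le0.01 .
\]
By It\^o's formula and \eqref{eq:Sigma}, the positive process $Z_t=\log(e/\nu_t(\Gamma))$ has drift at most $\Sigma_{l+1}Z_t/2$ up to $\zeta$. Hence $\E Z_\zeta\le2r$, and the event $\{\zeta=\tau,\ Z_\tau\le200r\}$ has probability at least $0.98$.

\emph{Step 2: a coupling.} Draw $x\sim\nu_\zeta$, so that unconditionally $x\sim\nu$. On the event just described, let $y$ be the Brenier image of $x$ in $\nu_\tau(\cdot|\Gamma)$, and let
\[
z=x+t_*(y-x),\qquad t_*=10^{-6}/r .
\]
Off this event put $y=z=x$. On the event, the potential of $\nu_\tau$ exceeds $U/4+\tau|g|^2/2$ by a convex function. Moreover
\[
B_{g_j^2/2}(y,x)=\tfrac12(g_j(y)-g_j(x))^2+g_j(x)B_{g_j}(y,x)\ge\tfrac12(g_j(y)-g_j(x))^2 .
\]
Lemma~\ref{lem:transport} and Markov's inequality show that, with probability at least $0.95$,
\begin{equation}\label{eq:near}
y\in\Gamma,\qquad B_U(y,x)+\tau|g(y)-g(x)|^2\le Cr .
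\end{equation}
By the second part of that lemma and Pinsker's inequality, the law of $z$ is within $0.01$ of $\nu$ in total variation.

\emph{Step 3: linear statistics.} Fix a unit vector $s\in\R^J$ and a median $m$ of $\ip sg$ under $\nu$. The function $q=\sum_js_j^2\mathbf 1_{E_j}$ has mean at most $4p$. The events $q(x)\le40p$, $q(z)\le40p$ and $\ip s{g(x)}\le m$ have probabilities at least $0.9$, $0.89$ and $0.5$. So there are points $x,y,z\in\cC$ satisfying all three together with \eqref{eq:near}.

Put $\Delta_j=g_j(y)-g_j(x)$, and call $j$ quiet if $g_j(x)$ and $g_j(z)$ are both at most $1/D$. For quiet $j$, convexity gives
\[
-\frac1D\le\Delta_j=\ip{\nabla g_j(x)}{y-x}+B_{g_j}(y,x)\le\frac{g_j(z)-g_j(x)}{t_*}+B_{g_j}(y,x)\le\frac{Cr}{D}+B_{g_j}(y,x).
\]
On $\cC$ we have $|\Delta_j|\le A$ and $\sum_j|\Delta_j|\le2D$. Therefore
\[
\sum_{j\text{ quiet}}\Delta_j^2\le\frac{Cr}{D}\,2D+A\,B_U(y,x)\le CAr .
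\]
The remaining indices satisfy $\sum s_j^2\le80p$. Applying Cauchy--Schwarz to the two groups separately, we obtain
\[
\inf_\Gamma\,\ip sg-m\le\ip s\Delta\le C\sqrt{(A+p/\tau)\,r}.
\]
Take $\Gamma=\{\ip sg\ge m+t\}$, and then do the same with $-s$. This shows that $\ip sg$ has Gaussian tails with variance proxy $C(A+p/\tau)$. Such tails imply \eqref{eq:Sigma} with that constant, so
\[
\Sigma_l\le CA+CpL^4\Sigma_{l+1}\le CA+\Sigma_{l+1}/2 .
\]

\emph{Step 4: Lipschitz statistics.} Iterating gives $\Sigma_1\le CA$. For $\nu=\bar\mu$ and $l=0$ we therefore have $1/\tau\le CL^8$. Let $m$ be a median of $h(g)$, and choose a realisation of \eqref{eq:near} with $h(g(x))\le m$. Then $\inf_\Gamma h(g)-m\le CL^4\sqrt r$. As in Step 3, $h(g)$ has Gaussian tails with variance proxy $CL^8$, and the theorem follows.
\end{proof}

By the variational formula for entropy, Theorem~\ref{thm:conc} implies
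\begin{equation}\label{eq:T1}
|\nu(h(g_J))-\bar\mu(h(g_J))|\le\sqrt{S\,\KL(\nu|\bar\mu)}
\end{equation}
for every $\nu$ supported in $\cC_J$. Let $a(x)=(\min(g_j(x),A))_{j\le n}$ be the vector of capped pieces. For general $\nu$, the chain rule gives $\nu(\cC_J)\,\KL(\nu(\cdot|\cC_J)\,|\,\bar\mu)\le\KL(\nu|\mu)$. Kantorovich duality then gives a coupling of $x\sim\mu$ and $y\sim\nu$ with
\begin{equation}\label{eq:coupling}
\E|a_J(x)-a_J(y)|\le\sqrt{S\,\KL(\nu|\mu)}+A\sqrt n\,\nu(\cC_J^c)+\negl .
\end{equation}

\subsection{A Chain which Observes the Likelihood Terms}

Let $\Omega=[-\sigma^2/(2L),\sigma^2/(2L)]^n$. For $a\in[0,A]^n$, let $\mathcal N_a$ be the law $\mathcal N(a,\sigma^2I)$ conditioned on $\Omega$. The conditioning removes negligible mass. Define
\[
\chi(u)=\frac{(u-A)_+}{L}+\beta\int_A^{e^L}\frac{(u-t)_+}{t}\,dt ,
\]
so that $0\le\chi(u)\le2(u-A)_+/L$. For $\omega\in\Omega$ put
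\[
\mu_\omega(dx)=\frac1{Z(\omega)}\exp\Big(-U(x)-\sum_j\chi(g_j(x))-\frac{|\omega-a(x)|^2}{2\sigma^2}\Big)dx,
\qquad P_a=\int\mu_\omega\,\mathcal N_a(d\omega).
\]
One step of the chain moves from $x$ to a draw from $P_{a(x)}$.

The measure $\mu_\omega$ is curved, with $F_j(u)=u+\chi(u)+(\omega_j-\min(u,A))^2/(2\sigma^2)$. Indeed, $F_j'$ lies in $[1-1/L,1+1/L]$ below $A$ and in $[1+1/L,1+2/L]$ above $A$. The second derivative is $\beta$ on $(0,A)$ and $\beta/u$ on $(A,e^L)$. Because of $\chi$, the chain does not preserve $\pi$ exactly; the proof of Theorem~\ref{thm:outer} accounts for this.

\begin{lemma}\label{lem:kernel}
Each $P_a$ is admissible, and $\KL(P_b|P_a)\le\KL(\mathcal N_b|\mathcal N_a)\le|a-b|^2/(2\sigma^2)$.
\end{lemma}

\begin{proof}
The laws $\mathcal N_a$ form an exponential family with natural parameter $a/\sigma^2$. Their covariances are at most $\sigma^2I$, by the Brascamp--Lieb inequality. This gives the bound on relative entropy.

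The density of $P_a$ is proportional to $\exp(-U-\sum_j\chi(g_j)-\Xi(a(x)))$, where
\[
e^{-\Xi(b)}=\int_\Omega e^{-|\omega-b|^2/(2\sigma^2)}\,\frac{e^{-|\omega-a|^2/(2\sigma^2)}}{Z(\omega)}\,d\omega .
\]
The function $Z(\omega)e^{|\omega|^2/(2\sigma^2)}$ is a Laplace transform, hence log-convex. So the fraction is log-concave in $\omega$, and $\Xi$ is convex by Pr\'ekopa's theorem. Differentiation shows that $|\partial_j\Xi|\le1/L$ on $[0,A]^n$. Consequently, for $u\in[0,\infty)^n$, the minimum in
\[
\Psi(u)=\min_{b\in[0,A]^n}\Big\{\Xi(b)+\frac1L\sum_jb_j+\frac2L\sum_j(u_j-b_j)_+\Big\}
\]
is attained at $b_j=\min(u_j,A)$. The function $\Psi$ is convex and nondecreasing in each coordinate. The potential of $P_a$ equals
\[
\Big(1-\frac1L\Big)U+\Psi(g)+\sum_j\Big(\chi(g_j)-\frac{(g_j-A)_+}{L}\Big),
\]
and the last two terms are convex in $x$ and minimised at $0$.
\end{proof}

We allow the splitting to change from step to step. A superscript $k$ marks objects built from the $k$th splitting.

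\begin{theorem}\label{thm:outer}
Fix splittings $g^0,\dots,g^{5L}$. Let $x_0=0$ and $x_{k+1}\sim P^k_{a^k(x_k)}$. Suppose that
\begin{equation}\label{eq:adequate}
\PP\big(g^k_j(x_k)>1/D\big)\le p/2\qquad\text{for all $j$ and $k$}.
\end{equation}
Then the law of $x_{5L}$ is within $e^{-L}$ of $\pi$ in total variation.
\end{theorem}

\begin{proof}
\emph{Step 1: the conditional laws are resolved.} Let $\mathcal G_k$ be the set of $a$ for which $g^{k+1}$ resolves $P^k_a$. Let $\eta_k$ be such that, for every $1$-Lipschitz $h$, the variable $h(a^k(x_k))$ is within $L^7$ of some constant with probability at least $1-\eta_k$. We may take $\eta_0=0$. We show by induction that $\eta_k$ can be taken negligible.

By Lemma~\ref{lem:kernel} and Pinsker's inequality, $a\mapsto P_a^k(g_j^{k+1}>1/D)$ is $\sigma^{-1}$-Lipschitz. At $a=a^k(x_k)$ its mean is at most $p/2$, and it is within $L^{-6}$ of a constant with probability at least $1-\eta_k$. On that event it is at most $p$. A union bound gives
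\begin{equation}\label{eq:good}
\PP(a^k(x_k)\notin\mathcal G_k)\le e^L\eta_k .
\end{equation}
Let $h$ be $1$-Lipschitz. For $a\in\mathcal G_k$, apply Theorem~\ref{thm:conc} to $P_a^k$ and $g^{k+1}$, with $J$ the set of all indices. Under $P^k_a$, the variable $h(a^{k+1}(x))$ is then within $L^7/2$ of its mean $\bar h(a)$ on $\cC_J$, except with negligible probability. By \eqref{eq:T1} and Lemma~\ref{lem:kernel},
\[
|\bar h(a)-\bar h(b)|\le\sqrt S\,|a-b|/\sigma\le|a-b|/2\qquad(a,b\in\mathcal G_k).
\]
Extend $\bar h$ to a $\frac12$-Lipschitz function on the whole space and use the induction hypothesis. We may take $\eta_{k+1}=(e^L+1)\eta_k+\negl$, where the last term does not depend on $k$. Since $k\le5L$, all $\eta_k$ are negligible.

\emph{Step 2: comparison with a stationary chain.} Let $M_j^k$ be a median of $g^k_j$ under $\pi$, and put
\[
I_k=\{j:M_j^k>A/2\},\qquad\Phi_k=\sum_{j\in I_k}M_j^k .
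\]
By Lemma~\ref{lem:tails}, $\pi$ gives negligible mass to the complement of $\cC^k_{I_k^c}$, and
\[
\sum_j\pi(\chi(g_j^k))\le C\Phi_k/L+\negl .
\]

Suppose that $x_k$ has been coupled with some $y_k\sim\pi$, and omit the superscript $k$. Let $\pi_\omega$ be the law of $y$ given $\omega$ under the joint law $\pi(dy)\mathcal N_{a(y)}(d\omega)$. The kernel $\nu_y=\int\pi_\omega\,\mathcal N_{a(y)}(d\omega)$ preserves $\pi$. Define
\[
K_k=\KL(\nu_{y_k}\,|\,P_{a(x_k)}),\qquad e_k=\E\sqrt{K_k}.
\]
By Pinsker's inequality, the law of $x_{k+1}$ is within $e_k$ of $\pi$.

The measure $\pi(dy)\,e^{-\sum_j\chi(g_j(y))}\,\mathbf 1_\Omega(\omega)\,\mathcal N(a(y),\sigma^2I)(d\omega)$ has mass at most one, and its conditional law given $\omega$ is $\mu_\omega$. Comparing it with the joint law above, the chain rule gives $\E\,\KL(\pi_\omega|\mu_\omega)\le\sum_j\pi(\chi(g_j))+\negl$. A second use of the chain rule gives
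\[
K_k\le\frac{|a(x_k)-a(y_k)|^2}{2\sigma^2}+\int\KL(\pi_\omega|\mu_\omega)\,\mathcal N_{a(y_k)}(d\omega).
\]
Hence
\begin{equation}\label{eq:ek}
e_k\le\sigma^{-1}\,\E|a^k(x_k)-a^k(y_k)|+C\sqrt{\Phi_k/L}+\negl .
\end{equation}
In particular $e_0\le e^L$, because $\Phi_0\le4d$.

\emph{Step 3: contraction.} Given $(x_k,y_k)$, we couple $x\sim P^k_{a^k(x_k)}$ and $y\sim\nu_{y_k}$ in two ways. In both, $x$ has the law of $x_{k+1}$ and $y\sim\pi$. From here on, pieces and medians refer to the splitting $k+1$.

The first coupling is the Brenier coupling. Lemmas~\ref{lem:transport} and \ref{lem:kernel} give
\[
\E\big[B_U(y,x);\ K_k\le100e_k^2\big]\le200e_k^2 .
\]
Let $j\in I_{k+1}$. With probability at least $1/4$ we have $K_k\le100e_k^2$, $g_j(y)\ge M_j$, $g_j(x)\le1/D$ and $U(y)\le D$ all at once. In that case, since $g_j(x)\le\ip{\nabla g_j(x)}x$,
\[
B_{g_j}(y,x)\ge g_j(y)-|\nabla g_j(x)||y|\ge M_j-\sqrt{2/D}\,\sqrt{2D}\ge M_j/2 .
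\]
Summing over $j$ shows that $\Phi_{k+1}\le Ce_k^2$.

The second coupling defines $(x_{k+1},y_{k+1})$. If $a^k(x_k)\in\mathcal G_k$, use \eqref{eq:coupling} with $J=I_{k+1}^c$. Otherwise use any coupling; by \eqref{eq:good} this case contributes negligibly. The coordinates in $I_{k+1}$ add at most $A\sqrt{|I_{k+1}|}\le\sqrt{2A\Phi_{k+1}}$ to the distance. Thus
\[
\E|a^{k+1}(x_{k+1})-a^{k+1}(y_{k+1})|\le C\sqrt S\,e_k+\negl .
\]
Now \eqref{eq:ek} gives
\[
e_{k+1}\le C\big(\sqrt S/\sigma+L^{-1/2}\big)e_k+\negl\le e_k/2+\negl ,
\]
and so $e_{5L-1}\le e^{-L}$.
\end{proof}

\section{Finite Time Analysis of a Corrected Subsampling Process}\label{sec:inner}

Throughout this section $\mu\propto e^{-G}$ is curved, with $G=\sum_jG_j$ and $G_j=F_j(g_j)$. We prove the following.

\begin{theorem}\label{thm:inner}
A curved measure can be sampled to total variation error $e^{-L}$ with at most $C(n+d)L^{42}$ queries.
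\end{theorem}

\subsection{The Modified Kick}

Let $R=L^2$, and let $[v]$ denote $v\in\R$ clipped to $[-R,R]$. For $0<\delta\le1/(10R)$ put $Q_s(v)=1-s\delta[v]$ and $Q=Q_1$. Each $Q_s\gamma$ is a probability measure. Let $T_\delta$ be the time-one map of
\[
\frac{dv_s}{ds}=-\frac{\delta}{Q_s(v_s)} .
\]
We also need a move of bounded size which dissipates entropy. The kernel $\Pi$ tosses a fair coin to choose one of the partitions $\{[2k,2k+2)\}_{k\in\mathbb Z}$ and $\{[2k+1,2k+3)\}_{k\in\mathbb Z}$. It then redraws $v$ from $\gamma$ conditioned on the cell containing $v$. Write $\mathsf h(\nu)^2=\int(\sqrt{d\nu/d\gamma}-1)^2d\gamma$.

\begin{lemma}\label{lem:kick}
There is an absolute constant $C_0$ such that, whenever $\KL(\nu|\gamma)<\infty$,
\begin{multline}\label{eq:kick}
\KL(\nu T_\delta|\gamma)-\KL(\nu|\gamma)-\nu T_\delta(\log Q)+\nu(Q-1+\delta v)\\
+C_0\delta^2\big(\KL(\nu\Pi|\gamma)-\KL(\nu|\gamma)\big)\le-\delta^2\mathsf h(\nu)^2+\negl .
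\end{multline}
Define $m$ by $T_\delta v-v+C_0\delta^2\int(v'-v)\,\Pi(v,dv')=-\delta(1+m(v))$. Then $|m|\le CR\delta$ and $|\nu(m)|\le CR\delta\,\mathsf h(\nu)+\negl$.
\end{lemma}

\begin{proof}
Put $e(v)=v-[v]$. We have $\partial_s(Q_s\gamma)+\partial_v(-\delta\gamma)=\delta e\gamma$. So if $v_0\sim\nu$, the logarithm of the density of $v_s$ relative to $Q_s\gamma$ changes along trajectories at the rate $-\delta e(v_s)/Q_s(v_s)$. The first line of \eqref{eq:kick} therefore equals
\[
\delta\,\E\int_0^1\Big(e(v_0)-\frac{e(v_s)}{Q_s(v_s)}\Big)ds .
\]
Since $e$ and $[v]$ have the same sign, $e/Q_s\ge e$. The function $e$ is $1$-Lipschitz and vanishes on $[-R,R]$, and $|v_s-v_0|\le2\delta$. So the display is at most
\[
2\delta^2\nu(|v|>R-1)\le4\delta^2\mathsf h(\nu)^2+4\delta^2\gamma(|v|>R-1)=4\delta^2\mathsf h(\nu)^2+\negl .
\]

Let $u=\sqrt{d\nu/d\gamma}$ and $I_k=[k,k+2)$. Convexity of entropy and the inequality $\mathrm{Ent}(u^2)\ge\Var(u)$ give
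\[
\KL(\nu|\gamma)-\KL(\nu\Pi|\gamma)\ge\frac12\sum_{k\in\mathbb Z}\gamma(I_k)\Var_{\gamma(\cdot|I_k)}(u).
\]
Let $\gamma_k$ be the mass of $[k,k+1)$ and let $u_k$ be the mean of $u$ there. The right side controls the variances within the unit intervals. It also controls $\sum_k\min(\gamma_k,\gamma_{k+1})(u_{k+1}-u_k)^2$. The masses $\gamma_k$ decrease at least geometrically away from the origin, so by the discrete Cheeger inequality this sum controls the variance of $(u_k)$. Hence the right side is at least $c\Var_\gamma(u)\ge c\,\mathsf h(\nu)^2/2$. Choosing $C_0$ large proves \eqref{eq:kick}.

The bound on $|m|$ holds because $|1/Q_s-1|\le2R\delta$ and $\Pi$ moves by at most $2$. If $v_0\sim\gamma$, the law of $v_s$ agrees with $Q_s\gamma$ on the image of $[-R+1,R-1]$. Hence $\E[1/Q_s(v_s)]=1+\negl$. Since $\Pi$ preserves $\gamma$, we get $\gamma(m)=\negl$. The last claim follows from $\TV(\nu,\gamma)\le\mathsf h(\nu)$.
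\end{proof}

\subsection{The Process and its Convergence}

Fix thresholds $w_j\in[A,101D]$. Put $\Lambda=R^2L/\beta=L^{31}$ and $\lambda_j=\Lambda w_j$. The process $(X_t,V_t)$ starts from two independent standard Gaussian vectors and follows $\dot X=V$ between the rings of independent Poisson clocks. Let $\delta_j=|\nabla G_j(X)|/\lambda_j$, and let $v_j$ be the component of $V$ along $\nabla G_j(X)$. The clocks act as follows.
\begin{enumerate}
\item At rate $1$, redraw $V$ from the standard Gaussian law $\gamma_d$.
\item For each $j$, at rate $\lambda_j$: if $g_j(X)\le w_j$, replace $v_j$ by $T_{\delta_j}v_j$; otherwise replace it by $v_j-\delta_j$.
\item For each $j$, at rate $\lambda_j$: if $g_j(X)\le w_j$, apply $\Pi$ to $v_j$ with probability $C_0\delta_j^2$.
\end{enumerate}
Nothing happens when $\nabla G_j(X)=0$. Each ring costs at most one query, and there is no time discretisation. By \eqref{eq:smooth}, $\delta_j\le1/\Lambda$ whenever $g_j(X)\le w_j$.

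Let $\rho_t$ be the law of $(X_t,V_t)$. Put $H=\KL(\rho_t|\mu\otimes\gamma_d)$, $H_x=\KL(\mathrm{law}(X_t)|\mu)$ and $H_v=H-H_x$. Let $Y\sim\mu$ be the Brenier image of $X=X_t$, and let $\cW(t)=\frac12\E|X-Y|^2$. Index the clocks by $b$, with rates $\lambda_b$ and kernels $K_b$. The mean force is $\mathcal F(x,v)=\sum_b\lambda_b\int(v'-v)K_b(x,v;dv')$. The next two lemmas are proved in the appendix. The second is a version of the acceleration inequality of \cite{Lu}.

\begin{lemma}\label{lem:entropy}
Let $Q_b(x,v)$ be measurable functions with values in $[\frac12,\frac32]$. In integrated form over every time interval,
\[
H'\le\E\ip{\nabla G(X)}V+\sum_b\lambda_b\Big(\KL(\rho K_b|\mu\otimes\gamma_d)-H-\rho K_b(\log Q_b)+\rho(Q_b-1)\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:virial}
In the sense of distributions in $t$,
\[
\cW''\le2H_v-H_x+\E[G(X)-G(Y)]+\E\ip{X-Y}{\mathcal F(X,V)} .
\]
\end{lemma}

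The effect of thresholds which are too low is measured by
\[
\Phi(w)=\sum_j\mu\big(g_j\mathbf 1_{g_j>w_j/2}\big)\le2d .
\]

\begin{proposition}\label{prop:run}
At a time $t=CL^2$ we have $H_x\le C\beta\,\Phi(w)/L+e^{-L^2}$.
\end{proposition}

\begin{proof}
Write $\vartheta=C\beta\Phi(w)/L+\negl$ and $b_j=B_{F_j}(g_j(X),g_j(Y))$. We have $B_{G_j}(X,Y)=b_j+F_j'(g_j(Y))B_{g_j}(X,Y)$. The inverse of a Brenier map is a Brenier map, so Lemma~\ref{lem:transport} gives
\begin{equation}\label{eq:breg}
\E\sum_jb_j+\tfrac12\E B_U(X,Y)\le H_x .
\end{equation}
In particular $\cW\le2H_x$.

\emph{Entropy.} Apply Lemma~\ref{lem:entropy}. For the $j$th clock of type 2, take $Q_b=1-\delta_j[v_j]$ on $\{g_j\le w_j\}$. In all other cases take $Q_b=1$. Note that $\ip{\nabla G}V=\sum_j\lambda_j\delta_jv_j$. The clock of type 1 contributes $-H_v$.

Let $\nu_j$ be the law of $v_j$ given $X$ and the part of $V$ orthogonal to $\nabla G_j(X)$. On $\{g_j(X)\le w_j\}$, the terms with index $j$ equal $\lambda_j$ times the left side of \eqref{eq:kick} for $\nu_j$. On the complement they equal $\lambda_j\delta_j^2/2$. Set
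\[
\cD=H_v+\sum_j\lambda_j\E\big[\delta_j^2\,\mathsf h(\nu_j)^2;\ g_j(X)\le w_j\big].
\]
Using \eqref{eq:smooth} to bound $|\nabla G_j(X)|^2$, we obtain
\[
H'\le-\cD+\frac C\Lambda\sum_j\E\big[B_{g_j}(X,Y)+g_j(Y);\ g_j(X)>w_j\big]+\negl .
\]
If $g_j(X)>w_j$ and $g_j(Y)\le w_j/2$, then \eqref{eq:curved} gives $b_j\ge c\beta w_j\ge c\beta g_j(Y)$. So by \eqref{eq:breg} the sum is at most $CH_x/\beta+\Phi(w)$, and
\begin{equation}\label{eq:H}
H'\le-\cD+CH/L+\vartheta .
\end{equation}

\emph{Acceleration.} Let $m_j=\E[\nu_j(m)\,|\,X]$ on $\{g_j(X)\le w_j\}$, and $m_j=0$ elsewhere. Then
\[
\E[\mathcal F\,|\,X]=-\E[V|X]-\sum_j(1+m_j)\nabla G_j(X).
\]
Lemma~\ref{lem:kick} gives $|m_j|\le CR/\Lambda<1$ and $\sum_j\lambda_j\E m_j^2\le CR^2\cD+\negl$. Since $\E|\E[V|X]|^2\le2H_v$, we have $|\E\ip{X-Y}V|\le H_x/4+8H_v$. By convexity, $\ip{\nabla G_j(X)}{X-Y}\ge G_j(X)-G_j(Y)$. As $1+m_j>0$, Lemma~\ref{lem:virial} yields
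\[
\cW''\le10H_v-\tfrac34H_x+\sum_j\E\big[|m_j|\,|G_j(X)-G_j(Y)|\big].
\]
The last sum is the effect of friction, and only the event $g_j(X)\le w_j$ contributes to it. If also $g_j(Y)\le2w_j$, then \eqref{eq:curved} gives $(G_j(X)-G_j(Y))^2\le Cw_jb_j/\beta$. Young's inequality then gives
\[
|m_j|\,|G_j(X)-G_j(Y)|\le\frac{\lambda_jm_j^2}{R^2}+\frac{CR^2b_j}{\beta\Lambda}=\frac{\lambda_jm_j^2}{R^2}+\frac{Cb_j}{L}.
\]
If instead $g_j(Y)>2w_j$, the same product is at most $CRg_j(Y)/\Lambda$. Summing and using \eqref{eq:breg}, we find
\begin{equation}\label{eq:W}
\cW''\le C\cD-H/2+\vartheta .
\end{equation}

\emph{Contraction.} Let $T\ge1$ be an absolute constant, fixed below, and put $M=H(0)+T\vartheta$. For large $L$, \eqref{eq:H} and Gronwall's inequality show that on $[0,T]$
\[
H\le2M,\qquad\int_0^T\cD\le2M,\qquad H(t)\ge H(T)-CTM/L-T\vartheta .
\]
Test \eqref{eq:W} against $\varphi(t/T)$, where $\varphi$ is a fixed smooth probability density with compact support in $(0,1)$. Since $0\le\cW\le4M$, this gives
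\[
\frac T2\Big(H(T)-\frac{CTM}{L}-T\vartheta\Big)\le CM+T\vartheta .
\]
Choose $T$ large, and then $L$ large. We obtain $H(T)\le H(0)/2+C\vartheta$. The same holds on every interval of length $T$. Finally $H(0)\le Cnd\le e^{3L}$, and the claim follows by iteration.
\end{proof}

\subsection{Learning the Thresholds}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
Start with $w_j=A$ and perform $10L$ rounds. In each round, make $L^2$ independent runs as in Proposition~\ref{prop:run}, and discard the outputs with $U>D$. The new thresholds are
\[
w_j'=A+100\max_xg_j(x),
\]
where the maximum is over the retained outputs and is zero if there are none. Thus $w_j'\le101D$ and $\sum_jw_j'\le nA+100L^2D$.

Let $X$ be the output of a further independent run with thresholds $w$. Here $H_x\le d$, so Lemma~\ref{lem:tails}(a) and the entropy inequality give $\E U(X)\le Cd$. Hence $\PP(U(X)>D)\le1/8$. Except with probability $n(7/8)^{L^2}$, the new thresholds therefore satisfy $\PP(g_j(X)>w_j'/100)\le1/4$ for every $j$. Assume that they do.

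Let $M_j\le4d$ be a median of $g_j$ under $\mu$. If $M_j\le w_j'/4$, the index $j$ contributes negligibly to $\Phi(w')$, by Lemma~\ref{lem:tails}(b). Otherwise it contributes at most $CM_j$. In this second case, with probability at least $1/4$ we have both $g_j(X)\le M_j/25$ and $g_j(Y)\ge M_j$. On that event $b_j\ge c\beta M_j$, by \eqref{eq:curved}. So \eqref{eq:breg} and Proposition~\ref{prop:run} give
\[
\Phi(w')\le CH_x/\beta+\negl\le\Phi(w)/2+e^{-L^2/2}.
\]
After $10L$ rounds, $\Phi(w)\le e^{-5L}$. We return the output of one more run. By Pinsker's inequality its error is at most $e^{-L}$, including the probability that some round fails.

There are $CL^3$ runs. Each lasts a time $CL^2$ and has total clock rate at most $C(n+d)L^{37}$. This gives the stated cost in expectation. Poisson tails allow us to stop at a constant multiple of it, with negligible additional error.
\end{proof}

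\section{The Cost of a Posterior Draw}\label{sec:main}

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds. Let $x_{\rm in}\in\R^d$, $\varepsilon\in(0,1)$ and
\[
L=\Big\lceil C\log\Big(2+N+\kappa+d+\frac1\varepsilon+\frac{|\nabla f(x_{\rm in})|}{\sqrt\alpha}\Big)\Big\rceil .
\]
There is a randomised algorithm which, given $x_{\rm in}$, makes at most
\[
(N+\kappa+d^2)\,L^{70}
\]
queries on every run, and whose output is within $\varepsilon$ of the posterior \eqref{eq:post} in total variation.
\end{theorem}

\begin{proof}
Centre the problem as in Section~\ref{sec:review}. Suppose first that curved measures can be sampled exactly. Let $n_i^0=\lceil\max(1,\ell_i)\rceil$. For $k=1,\dots,5L$ in turn, use the splittings already chosen to generate $L^7$ fresh independent copies $x_k^{(r)}$ of the state $x_k$ in Theorem~\ref{thm:outer}. Then set
\[
n_i^k=n_i^0+\Big\lceil D\max_r\psi_i(x_k^{(r)})\Big\rceil .
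\]
Abort if some copy has $U>D$. This has negligible probability, because each $P_a$ is admissible. Otherwise
\[
\sum_in_i^k\le2N+\kappa+L^7D^2=2N+\kappa+d^2L^{15}\le e^L .
\]
For given $i$ and $k$, condition \eqref{eq:adequate} fails with probability at most $(1-p/2)^{L^7}\le e^{-L^2/2}$. So it holds throughout, except with probability $e^{-L}$. Run the chain once more, independently, and return $x_{5L}$. Theorem~\ref{thm:outer} applies conditionally on the splittings.

This procedure uses at most $CL^9$ draws from curved measures. Replacing them with the algorithm of Theorem~\ref{thm:inner} changes the output law by at most $CL^9e^{-L}$. The total error is then below $\varepsilon$, and the total number of queries is at most $C(N+\kappa+d^2)L^{15+42+9}$.
\end{proof}

Together with Proposition~\ref{prop:lower}, this shows that the query complexity is $\widetilde\Theta(N)$ when $\kappa+d^2=O(N)$ and $\varepsilon\le1/5$.

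\section{Logistic Regression}\label{sec:logit}

Consider covariates $z_i\in\R^d$ with $|z_i|\le1$, labels $y_i\in\{-1,1\}$ and a standard Gaussian prior:
\[
\pi(x)\propto\exp\Big(-\frac{|x|^2}2-\sum_{i=1}^N\log\big(1+e^{-y_i\ip{z_i}x}\big)\Big).
\]
Counting the prior as one more term, Assumption~\ref{ass} holds with $\alpha=1$ and $\kappa\le1+N/4$. Also $|\nabla f(0)|\le N/2$. Theorem~\ref{thm:main} gives an $\varepsilon$-accurate draw after
\[
(N+d^2)\,\mathrm{polylog}(Nd/\varepsilon)
\]
likelihood evaluations, whereas the bound of \cite{CCDR} is $\widetilde O(N^{3/2}d^{1/2})$. The guarantee holds for every data set. This includes separable data, collinear covariates and misspecified models, so no Gaussian approximation needs to be valid.

\section{Conclusion}\label{sec:concl}

For smooth strongly log-concave posteriors with $N\gtrsim\kappa+d^2$, an accurate draw costs the same as reading the data, up to logarithmic factors. The subsampling bias studied in \cite{VZT} can be made negligible at polylogarithmic cost, and the friction caused by doing so can be controlled for arbitrary convex terms. The result has three limitations.
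\begin{itemize}
\item For $\kappa\gg N$, optimisation can be accelerated to $\widetilde O(N+\sqrt{N\kappa})$ queries \cite{AZ}. We do not obtain this rate.
\item We do not know whether the term $d^2$ is necessary. Some dependence on $d$ beyond logarithms is unavoidable, already for $N=1$ and $\kappa=2$ \cite{ZS}.
\item The power of $L$ is large and has not been optimised. The algorithm as stated is not meant for practical use.
\end{itemize}

\appendix
\section{Entropy and Acceleration along the Process}

We work on a bounded time interval. In this appendix $C'$ may depend on all parameters, since it serves only to justify limits. Write $\cE(\rho)=\int\rho\log\rho$.

Each jump either redraws $V$ or changes it by at most $C'(1+|X|)$. Conditionally on the clocks, the moments of $(X,V)$ therefore grow at most exponentially in the number of jumps. Since that number is Poisson, all moments are bounded.

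Each jump also raises $\cE$ by at most $C'(1+\E|V|^2)$. Indeed, for fixed $x$, moves of type 2 are uniformly bi-Lipschitz in $v$, and the other moves do not increase entropy relative to $\gamma_d$. Free flight preserves $\cE$. By convexity of $\cE$, the quantities $\cE(\rho_t)$ and $\cE(\rho_tK_b)$ are bounded above. The moment bounds show that they are bounded below.

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $S_u(x,v)=(x+uv,v)$ and $\lambda_*=\sum_b\lambda_b$. Conditioning on the last jump gives
\[
\rho_{t+h}=e^{-\lambda_*h}\,\rho_t\circ S_{-h}+\sum_b\int_0^h\lambda_be^{-\lambda_*u}\,(\rho_{t+h-u}K_b)\circ S_{-u}\,du .
\]
In particular $t\mapsto\rho_t$ is continuous in $L^1$. Apply the log-sum inequality to this mixture. Use the reference function $1$ for the first component and $Q_b\circ S_{-u}$ for the others. Bounding the logarithm of the mixed reference function by $\log q\le q-1$, we get
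\begin{multline*}
\cE(\rho_{t+h})\le e^{-\lambda_*h}\cE(\rho_t)+\sum_b\int_0^h\lambda_be^{-\lambda_*u}\Big(\cE(\rho_{t+h-u}K_b)\\
-\rho_{t+h-u}K_b(\log Q_b)+\rho_{t+h}(Q_b\circ S_{-u}-1)\Big)du .
\end{multline*}
It follows that $\cE(\rho_t)-C't$ is nonincreasing, so $\cE(\rho_t)$ is Riemann integrable. Sum the inequality over a partition and let the mesh tend to zero, using continuity in $L^1$ for the last term. This gives, in integrated form,
\[
\frac d{dt}\cE(\rho)\le\sum_b\lambda_b\Big(\cE(\rho K_b)-\cE(\rho)-\rho K_b(\log Q_b)+\rho(Q_b-1)\Big).
\]
Up to a constant, $H=\cE(\rho)+\E[G(X)+|V|^2/2]$. The function $G$ is locally Lipschitz and $X_t$ has a density, so $\frac d{dt}\E G(X)=\E\ip{\nabla G(X)}V$. Adding this and Dynkin's formula for $|V|^2/2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:virial}]
We follow the argument of \cite{Lu} after smoothing the position. Let $\widetilde X=X_t+rZ$, where $Z$ is independent with density proportional to $\exp(-\sqrt{1+|z|^2})$. The first two derivatives of this density are bounded by a multiple of the density. Let $q_t$ be the density of $\widetilde X$. Let $u_t$ and $\Theta_t$ be the mean and covariance of $V$ given $\widetilde X$. These fields are locally Lipschitz, and Dynkin's formula gives
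\[
\partial_tq+\dv(qu)=0,\qquad\mathsf a:=\partial_tu+(u\cdot\nabla)u=\E[\mathcal F|\widetilde X]-q^{-1}\dv(q\Theta).
\]
We have $|\mathsf a|\le\E\big[|\mathcal F|+C'|V|^2\,\big|\,\widetilde X\big]$, so $u_t$ and $\mathsf a_t$ are bounded in $L^2(q_t)$. By \cite[Proposition 8.1.8]{AGS}, there is a random solution of $\dot\xi_t=u_t(\xi_t)$ with $\xi_t\sim q_t$. As a curve in $L^2$ it has a Lipschitz derivative, and $\ddot\xi_t=\mathsf a_t(\xi_t)$.

Let $T$ be the Brenier map from $q_t$ to $\mu$, and put $\widetilde\cW(t)=\frac12W_2^2(q_t,\mu)$. Then $\widetilde\cW(t\pm h)\le\frac12\E|\xi_{t\pm h}-T(\xi_t)|^2$, with equality at $h=0$. Taking second differences gives, in the sense of distributions,
\[
\widetilde\cW''\le\int\big(|u|^2+\ip{x-T(x)}{\mathsf a}\big)\,q\,dx .
\]
Integrate the term containing $\dv(q\Theta)$ by parts. The moment bounds justify this with a cutoff. The singular part of the derivative of $T$ is positive semidefinite and can be dropped, so this term is at most $\int(\tr\Theta-\tr(\Theta\nabla T))\,q$. We now use three facts:
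\[
\tr(\Theta\nabla T)\ge d+\log\det\Theta+\log\det\nabla T,\qquad\int q\log\det\nabla T=\cE(q)-\cE(\mu),
\]
\[
\int\big(|u|^2+\tr\Theta-d-\log\det\Theta\big)\,q\le2H_v .
\]
The first is $s\ge1+\log s$ applied to eigenvalues. The second is the Monge--Amp\`ere identity \cite{McC}. The third holds because Gaussians maximise entropy for a given covariance, and because replacing $X$ by $\widetilde X$ can only decrease the conditional relative entropy of $V$. Together they give
\[
\widetilde\cW''\le2H_v+\cE(\mu)-\cE(q_t)+\E\ip{\widetilde X-T(\widetilde X)}{\mathcal F}.
\]

Let $r\to0$. Then $\widetilde\cW\to\cW$ uniformly. By stability of optimal plans \cite[Theorem 5.20]{Vil}, the law of $(X,T(\widetilde X))$ converges to that of $(X,Y)$. Since $Y$ is a function of $X$ and has the same law as $T(\widetilde X)$, it follows that $T(\widetilde X)\to Y$ in $L^2$. Lower semicontinuity gives $\liminf\cE(q_t)\ge\cE(\mathrm{law}(X))$. The right side of the last display is bounded above uniformly in $r$ and $t$, so Fatou's lemma applies against nonnegative test functions. Finally,
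\[
\cE(\mu)-\cE(\mathrm{law}(X))=-H_x+\E[G(X)-G(Y)],
\]
which completes the proof.
\end{proof}

\end{document}
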